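\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Qnr}{\mathbb Q_p^{\mathrm{nr}}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\mc}{\mathcal}
\newcommand{\rato}{\dashrightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\id}{id}
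\numberwithin{equation}{section}

\title[Dense algebraic orbits on symplectic fourfolds]{Zariski-dense algebraic orbits on irreducible symplectic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a birational transformation of a projective irreducible symplectic fourfold defined over $\Qb$. We prove that some algebraic point has a Zariski-dense orbit as soon as the first dynamical degree of $f$ is greater than $1$. As a corollary, the Zariski dense orbit conjecture holds for all birational transformations of irreducible symplectic fourfolds, over every algebraically closed field of characteristic zero. Invariant Lagrangian surfaces are ruled out by a $p$-adic symplectic action, and the other invariant surfaces by a bound on their degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon X\rato X$ be a dominant rational self-map of a projective variety over an algebraically closed field $k$ of characteristic zero. If $f$ leaves a non-constant rational function invariant, no orbit is Zariski-dense. The \emph{Zariski dense orbit conjecture} \cite{ABR,MS} predicts that otherwise some point of $X(k)$ has a well-defined, Zariski-dense orbit. For uncountable $k$ this is a theorem of Amerik and Campana \cite{AC}. Their argument discards countably many subvarieties, so it says nothing about $k=\Qb$. Over $\Qb$ the conjecture is known for birational transformations of surfaces \cite{Xi1}. Matsuzawa and Xie \cite{MX} proved it for birational transformations whose dynamical degrees satisfy $\lambda_3<\lambda_1$, and so for those of threefolds with $\lambda_1>1$.

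We consider \emph{irreducible symplectic} (or hyperk\"ahler) manifolds: $X$ is simply connected and $H^0(X,\Omega^2_X)$ is generated by a symplectic form $\sigma$. In this case $\lambda_1(f)$ is the spectral radius of $f^*$ on $H^2(X)$. Lo Bianco showed that very general complex orbits are dense when $\lambda_1(f)>1$ \cite{LB1}, and proved the converse for the $K3^{[n]}$ and generalized Kummer types by $p$-adic integration \cite{LB2}. Our main result produces a dense orbit over any ground field, in dimension four and for any deformation type.

\begin{THM}\label{main}
Let $X$ be a projective irreducible symplectic fourfold over an algebraically closed field $k$ of characteristic zero, and let $f\colon X\rato X$ be a birational transformation with $\lambda_1(f)>1$. Then some point of $X(k)$ has a well-defined and Zariski-dense orbit.
\end{THM}

Here $\lambda_3(f)=\lambda_1(f)$, so the criterion of \cite{MX} never applies. That criterion excludes invariant surfaces because heights grow too slowly on them. In our setting the invariant surfaces on which heights grow at the full rate $\lambda_1(f)$ can be Zariski-dense (see \S\ref{examples}). We have to show that they miss some algebraic point, and we do so in every dimension.

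\begin{THM}\label{general}
Let $X$ be a projective irreducible symplectic manifold of dimension $d\geq4$ over $k$, let $f$ be a birational transformation with $\lambda_1(f)>1$, and let $X^\circ\subset X$ be a dense open subset. Then there is a point of $X(k)$ whose orbit is well defined, stays in $X^\circ$, and has a Zariski closure of dimension at least $3$.
\end{THM}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite[Main Theorem]{LB1}, $f$ has finitely many periodic hypersurfaces. Apply Theorem \ref{general} to their complement. A three-dimensional component of the orbit closure would be a periodic hypersurface meeting $X^\circ$, so the closure is $X$.
\end{proof}

\begin{COR}\label{equiv}
For a birational transformation $f$ of a projective irreducible symplectic fourfold $X$ over $k$, the following are equivalent:
\begin{enumerate}
\item some point of $X(k)$ has a Zariski-dense orbit;
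\item every $f$-invariant rational function is constant;
\item $\lambda_1(f)>1$.
\end{enumerate}
In particular $f$ satisfies the Zariski dense orbit conjecture.
\end{COR}

\begin{proof}
Only $(2)\Rightarrow(3)$ remains, and we may take $k=\C$. Suppose that $\lambda_1(f)=1$ and that $f$ has infinite order. Then $f^*$ is a parabolic isometry of $\NS(X)=\Pic(X)$, and fixes a non-zero class $L$ on the boundary of the positive cone. On a very general deformation of $(X,L)$ the class $L$ is nef \cite{Hu}, hence semiample by the SYZ theorem \cite{EM,OAI}. By semicontinuity, $h^0(X,mL)\geq2$ for some $m$. By \cite{LB2}, $f$ acts on $\Pj H^0(X,mL)$ with finite order. Thus an iterate of $f$, and therefore $f$ itself, has a non-constant invariant function.
\end{proof}

The preprints \cite{EM,OAI} are used only in this corollary, and only for fourfolds which are not of one of the two known types.

\begin{rem}
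An orbit is defined over a single number field. So for $k=\Qb$ the fourfolds of Theorem \ref{main} have potentially dense rational points, as do $K3$ surfaces with infinitely many automorphisms \cite{BT}. For earlier results on potential density of symplectic fourfolds, see \cite{AVo,ABR,HT,Xu}.
\end{rem}

\begin{rem}
We do not prove the conjecture in dimension six or more. Our argument uses the classification of surfaces and does not treat larger orbit closures.
\end{rem}

\section{Examples}\label{examples}

\begin{ex}
Let $g$ be a symplectic automorphism of a $K3$ surface $S$ with $\lambda_1(g)>1$, and let $f$ be the induced automorphism of $S^{[2]}$. For $n\geq1$, the pairs $\{y,g^n(y)\}$ sweep out an invariant surface on which $\sigma\neq0$ and on which $f$ has dynamical degree $\lambda_1(f)$. The union of these surfaces is Zariski-dense.
\end{ex}

\begin{ex}
Let $E$ be an elliptic curve and let $g\in\mathrm{SL}_2(\Z)$ have trace $4$. It acts on $E^2$ and on the associated generalized Kummer fourfold. Put $w_n=(g-2)g^n$, so that $\det w_n=-3$. The triples $\{2y,\ (w_n-1)y,\ -(w_n+1)y\}$ sweep out an invariant surface. It is Lagrangian, because
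$$\det(2)+\det(w_n-1)+\det(w_n+1)=6+2\det w_n=0.$$
So there may also be infinitely many invariant Lagrangian surfaces.
\end{ex}

\begin{ex}
Every deformation class with $b_2\geq5$ contains projective manifolds of Picard rank two with an automorphism such that $\lambda_1>1$ \cite{AV}. They carry no Lagrangian fibration. In dimension four Theorem \ref{main} applies to all of them.
\end{ex}

\section{Elements of $p$-adic dynamics and heights}

This section collects known results.

\subsection{The $p$-adic flow}

\begin{thm}[\cite{Am,BGT,Po}]\label{flow}
Let $f$ be a birational transformation of a smooth variety $X$ over $\Qb$. After replacing $f$ by an iterate, there are an odd prime $p$, an embedding $\Qb\subset\C_p$ and a chart of $X_{\C_p}^{\mathrm{an}}$ isomorphic to a closed unit polydisc $U'$, with the following properties. The map $f$ is an open immersion on a Zariski neighbourhood of $U'$, it maps $U'$ onto itself, and $f\equiv\id \pmod{p^2}$ on $U'$. For some $R>1$ there is an analytic map
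$$\Phi\colon\{|t|\leq R\}\times U'\to U',\qquad \Phi(t,x)\equiv x\pmod p,$$
such that $\Phi(n,x)=f^n(x)$ for all $n\in\Z$.
\end{thm}

Let $U\subset U'$ be the closed polydisc of radius $|p|$ and let $\Delta=\{|t|\leq1\}$. Write $\gamma_x=\Phi(\cdot,x)\colon\Delta\to U$. A non-zero analytic function on $\Delta$ has finitely many zeros, so identities valid for $t\in\Z$ are valid on $\Delta$. In particular $\Phi$ is a flow. Orbits of points of $U$ will be indexed by $\Z$.

For an algebraic point $x\in U$, let $Z_x$ be the Zariski closure of its forward orbit. By the same principle $Z_x$ is the Zariski closure of $\gamma_x(\Delta)$. Hence it is irreducible, and it does not change when $f$ is replaced by a non-zero power. It is smooth along the orbit, since $f$ identifies its germs at the points of the orbit. If $X$ and $f$ are defined over $K$, then $Z_x$ is defined over $K(x)$.

\begin{lemma}\label{avoid}
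Let $B\subsetneq X$ be Zariski-closed. Every non-empty open subset of $U(\C_p)$ contains a non-empty open set of points whose orbits avoid $B$.
\end{lemma}

\begin{proof}
Take $x\notin B$ in the given set. Then $\gamma_x^{-1}(B)$ is finite, so it is disjoint from $t_0+\Z_p$ for suitable, arbitrarily small $t_0\in\C_p$. As $\Z_p$ is compact, $\Phi(\Z_p,x')$ avoids $B$ for all $x'$ close to $\gamma_x(t_0)$.
\end{proof}

\subsection{Hyodo--Kato cohomology}

We regard $U$, $\Delta$ and smooth projective varieties over $\C_p$ as dagger spaces, that is, we use overconvergent functions and forms. The de Rham cohomology of $U$ and $\Delta$ is then $\C_p$, in degree $0$. Let $\Qnr$ be the maximal unramified extension of $\Q_p$.

\begin{thm}[Colmez--Nizio\l{} \cite{CN1,CN2}]\label{HK}
There is a contravariant functor $\RG_{\mathrm{HK}}$ from smooth quasi-compact dagger spaces over $\C_p$ to the derived $\infty$-category of $\Qnr$-vector spaces, with finite-dimensional cohomology groups, and a natural equivalence
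$$\RG_{\mathrm{HK}}(\cdot)\otimes_{\Qnr}\C_p\simeq\RG_{\mathrm{dR}}(\cdot),$$
which for a point is induced by the inclusion $\Qnr\subset\C_p$.
\end{thm}

We will need neither Frobenius nor monodromy.

\subsection{Surfaces}\label{surfaces}

All heights are absolute logarithmic heights. Let $g$ be a birational transformation of a smooth projective variety $Y$ over $\Qb$, and let $h_Y\geq0$ be the height attached to a projective embedding.

\begin{enumerate}
\item[(S1)] If the orbit of $y$ is well defined, then $\limsup h_Y(g^ny)^{1/n}\leq\lambda_1(g)$ \cite{Ma}.
\item[(S2)] If $Y$ is a surface and $\lambda_1(g)>1$, then either $Y$ is rational, or its minimal model is a $K3$, Enriques or abelian surface, on which $g$ is an automorphism \cite{Ca,DF}. In the abelian case the two eigenvalues of $g^*$ on $H^1(Y,\mc O_Y)$ have moduli $\lambda_1(g)^{\pm1/2}$.
\item[(S3)] Let $g$ be an automorphism of a surface with $\lambda_1(g)>1$. There are nef classes $D^\pm\in\Pic(Y)_\R$ with $g^*D^\pm=\lambda_1(g)^{\pm1}D^\pm$, $(D^\pm)^2=0$ and $D^+\cdot D^->0$. They carry heights $\hat h^\pm=h_{D^\pm}+O(1)$ with $\hat h^\pm\circ g=\lambda_1(g)^{\pm1}\hat h^\pm$. There is a constant $C$ such that every $y$ with Zariski-dense orbit satisfies
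$$\hat h^\pm(y)>0,\qquad h_Y(y)\leq C\big(\hat h^+(y)+\hat h^-(y)+1\big);$$
see \cite{Ka}.
\end{enumerate}

\section{Proof of Theorem \ref{general}}

The proof has five steps.
\begin{enumerate}
\item Following \cite{MX}, we give a condition on $x$ which makes heights grow fast along its orbit. This excludes points, curves and surfaces of small dynamical degree.
\item We define a non-constant $p$-adic analytic function on $U$, the action. When $Z_x$ is an isotropic surface, the action of $x$ lies in a fixed nowhere dense subset of $\C_p$.
\item The remaining surfaces are birational to a $K3$ or abelian surface $Y$. If $\deg Z_x$ is large compared with the height of $x$, then $x$ has small canonical height on $Y$.
\item A condition on the field of definition of $x$ confines $Y$ to a finite list.
\item On each $Y$, points of bounded local degree above a prime $\ell$ cannot have small canonical height. We construct a dense set of points of bounded height which meet all these conditions.
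\end{enumerate}

\subsection{First reductions}\label{reductions}

It suffices to treat $k=\Qb$. Indeed, spread out $X$, $X^\circ$, $f$ and a resolution of its graph over a $\Qb$-variety, with $f$ regular on $X^\circ$. At a general closed point $s$ we have $\lambda_1(f_s)=\lambda_1(f)$. Given a suitable point $x_s$ of $X_s$, a multisection through $x_s$ defines a point $x\in X(k)$ whose orbit stays in $X^\circ$. The rank of evaluation of forms of a given degree on the orbit can only drop under specialization. So the orbit closure of $x$ has dimension at least that of $x_s$.

From now on $k=\Qb\subset\C$. Since $X^\circ$ is arbitrary, we may pass to an iterate of $f$ and to a birational model of $X$. Write $\lambda=\lambda_1(f)$.

The map $f$ is an isomorphism in codimension one, and $f^*$ is an isometry of the Beauville--Bogomolov form \cite{Hu}. Let $H$ be very ample. The limits $A^\pm=\lim\lambda^{-n}(f^{\pm n})^*H$ are eigenvectors of $f^*$ in the closed movable cone. Their sum $A$ has positive square, so it is big. A big movable class becomes nef on a smooth projective symplectic birational model \cite[Theorem 1.2]{MZ}. We may thus assume that
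\begin{equation}\label{A}
A\text{ is nef and big},\qquad f^*A+(f^{-1})^*A=(\lambda+\lambda^{-1})A.
\end{equation}
These properties persist for iterates. Since $X$ is projective, $f^*$ multiplies $\sigma$ by a root of unity. We may therefore assume that $f^*\sigma=\sigma$ and that the conclusion of Theorem \ref{flow} holds.

Finally, replace $f$ by $f^M$, where $M$ is a multiple of the order of every root of unity of degree at most $22$. This does not change the varieties $Z_x$. It ensures that $f$ acts trivially on $H^2(V,\mc O_V)$ whenever a resolution $V$ of $Z_x$ is birational to a $K3$ surface. The map $f$ is now fixed.

\subsection{Growth of heights}

Let $h\geq0$ be a height on $X$ attached to $H$. We also write $h$ for the Weil height on affine space.

\begin{lemma}\label{upper}
There are a closed subset $B_1\subsetneq X$ and a constant $C_1$ such that
$$h(f^nx)\leq C_1\lambda^{|n|}(h(x)+1)\qquad(n\in\Z)$$
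for every algebraic point $x\in U$ whose orbit avoids $B_1$.
\end{lemma}

\begin{proof}
Let $\eta_1,\eta_2\colon W\to X$ resolve $f=\eta_2\eta_1^{-1}$, with $W$ smooth and $\eta_1$ an isomorphism over the domain of $f$. As $A$ is nef, the negativity lemma shows that $\eta_1^*f^*A-\eta_2^*A$ is an effective exceptional divisor. Hence $h_A\circ f\leq h_{f^*A}+O(1)$ on the domain of $f$, and likewise for $f^{-1}$. As $A$ is big, $h_A\geq ch-O(1)$ outside a proper closed subset $B_1$, for some $c>0$.

Put $u_n=h_A(f^nx)+C$, with $C$ large and independent of $x$. By \eqref{A}, and since $\lambda+\lambda^{-1}>2$,
$$u_n\geq c\,h(f^nx)\geq0,\qquad u_{n+1}+u_{n-1}\leq(\lambda+\lambda^{-1})u_n.$$
Thus $u_n-\lambda^{-1}u_{n-1}\leq\lambda^n(u_0-\lambda^{-1}u_{-1})\leq\lambda^nu_0$ for $n\geq0$, and so $u_n\leq\lambda^nu_0/(1-\lambda^{-2})$. The case $n\leq0$ is symmetric.
\end{proof}

The next lemma is a uniform version of an argument of Matsuzawa and Xie \cite[\S3]{MX}.

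\begin{lemma}\label{lower}
Let $\lambda'<\lambda$. There are a finite morphism $\pi\colon X\to\Pj^d$, with affine coordinates $(t,w)\in\mathbb A^1\times\mathbb A^{d-1}$, a closed subset $B_2\subsetneq X$ and a constant $C_2$ with the following property. If the orbit of an algebraic point $x\in U$ avoids $B_2$ and
\begin{equation}\label{unbalanced}
h(t(x))\geq C_2\big(h(w(x))+1\big),
\end{equation}
then $\limsup h(f^nx)^{1/n}\geq\lambda'$.
\end{lemma}

\begin{proof}
The numbers $\lambda_i(f)/\lambda_{i-1}(f)$ are non-increasing, start with $\lambda$ and have product $1$. Let $\mu$ be the largest one which is smaller than $\lambda$. We may assume $\lambda'>\max(\mu,1)$. Let $H_m$ be the pull-back of $H$ by $f^m$ on a resolution. Xie's recursive inequality (\cite{Xi2}, see also \cite[\S3]{MX}) says that, for $0<\epsilon<1$ and $m$ large, $H_{2m}+(\lambda\mu)^mH-(\epsilon\lambda)^mH_m$ is big. Choose $\epsilon$ with $\epsilon\lambda>\max(\lambda',\lambda\mu/\lambda')$, and put $\beta_1=(\lambda')^m$, $\beta_2=(\lambda\mu/\lambda')^m$. For $m$ large,
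$$H_{2m}-(\beta_1+\beta_2)H_m+\beta_1\beta_2H\ \text{ is big},\qquad (H_m-\beta_2H)\cdot H^{d-1}>0.$$
Set $\psi=h\circ f^m-\beta_2h$. By the first property there is a constant $C\geq0$ such that, outside a proper closed subset,
\begin{equation}\label{rec}
\psi\circ f^m-C\geq\beta_1(\psi-C).
\end{equation}

Let $\pi$ be a general linear projection. A general fibre of $w\colon X\rato\Pj^{d-1}$ is a curve of class $H^{d-1}$ which avoids the indeterminacy locus of $f^m$. For small $c>0$, the class $H_m-(\beta_2+c)H$ has positive degree on the generic fibre. On a common resolution it therefore becomes $\R$-linearly equivalent to an effective divisor after adding a multiple of $w^*\mc O(1)$. Hence
$$\psi(x)\geq c\,h(x)-C'\big(h(w(x))+1\big)$$
outside a proper closed subset. If $C_2$ is large, \eqref{unbalanced} gives $\psi(x)\geq C+1$. Then \eqref{rec} gives $h(f^{m(n+1)}x)\geq\psi(f^{mn}x)\geq\beta_1^n$ for all $n\geq0$.
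\end{proof}

\subsection{The action and isotropic surfaces}

Choose an overconvergent $1$-form $\theta$ and an overconvergent function $S$ on $U$ with
$$d\theta=\sigma,\qquad dS=f^*\theta-\theta.$$
We define the \emph{action} of $x\in U$ as
$$a(x)=S(x)-\int_0^1\gamma_x^*\theta,$$
where the integral is computed with a primitive on $\Delta$. This is an analytic function of $x$. Let $v\neq0$ be the vector field generating the flow $\Phi_t$. The flow preserves $v$ and $\sigma$, so Cartan's formula gives
\begin{equation}\label{hamiltonian}
da=dS-\int_0^1\Phi_t^*(\mc L_v\theta-\iota_v\sigma)\,dt=\iota_v\sigma\neq0.
\end{equation}

In real symplectic geometry, the actions of two fixed points on a simply connected invariant Lagrangian submanifold differ by a period of the symplectic form. The proof below is a $p$-adic analogue of this fact.

\begin{prop}\label{isotropic}
There is a non-empty open subset $U_0\subset U(\C_p)$ with the following property. If $x\in U_0$ is algebraic, $Z_x$ is a surface and $\lambda_1(f|_{Z_x})>1$, then $\sigma$ does not vanish identically on $Z_x$.
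\end{prop}

\begin{proof}
\emph{Step 1: a relative cohomology group.} A \emph{datum} $\mc D=(V,W,D,F)$ consists of four smooth quasi-compact dagger spaces and of maps
$$\eta_1,\eta_2\colon W\to V,\quad \tau\colon D\to D,\quad i\colon D\to W,\quad j\colon F\to W$$
such that $\eta_2i=\eta_1i\tau$ and $\eta_1j=\eta_2j$. Let $H^*(\mc D)$ be the cohomology of the total complex of the commutative square
\begin{equation}\label{square}
\begin{tikzcd}[column sep=huge]
\RG_{\mathrm{dR}}(V)\ar[r,"\eta_2^*-\eta_1^*"]\ar[d,"(\eta_1i)^*"']&\RG_{\mathrm{dR}}(W)\ar[d,"{(i^*,j^*)}"]\\
\RG_{\mathrm{dR}}(D)\ar[r,"{(\tau^*-1,\,0)}"]&\RG_{\mathrm{dR}}(D)\oplus\RG_{\mathrm{dR}}(F),
\end{tikzcd}
\end{equation}
with the upper left term unshifted. This total complex is a finite homotopy limit, so it can also be formed with $\RG_{\mathrm{HK}}$. By Theorem \ref{HK}, $H^*(\mc D)$ has a $\Qnr$-structure. It is compatible with morphisms of data and with the long exact sequences of \eqref{square}.

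With a suitable choice of signs, forms $\alpha\in\Omega^2(V)$, $\beta\in\Omega^1(D)$ and $s\in\mc O(D)$ define a class $[\alpha,\beta,s]\in H^2(\mc D)$, with zero components on $W$ and $F$, whenever
$$d\alpha=0,\qquad\eta_2^*\alpha=\eta_1^*\alpha,\qquad(\eta_1i)^*\alpha=d\beta,\qquad\tau^*\beta-\beta=ds.$$
For $G\in\mc O(D)$ we have $[0,dG,\tau^*G-G]=0$.

\emph{Step 2: definition of $U_0$.} Let $\eta_1,\eta_2\colon W\to X$ be as in the proof of Lemma \ref{upper}. Let $F$ be the disjoint union of resolutions of the irreducible components of $\{\eta_1=\eta_2\}\subset W$. With $\tau=f|_U$ we obtain a datum $\mc D_X=(X,W,U,F)$ and a class
$$\xi=[\sigma,\theta,S]\in H^2(\mc D_X).$$
Let $\xi_1,\dots,\xi_r\in\C_p$ be the coordinates of $\xi$ in a $\Qnr$-rational basis. Let $\Lambda\subset\C_p$ be their span over the completion of $\Qnr$. Since $\C_p$ has infinite dimension over this complete field, $\Lambda$ is closed and has empty interior. By \eqref{hamiltonian}, $a$ is a submersion at some point. So
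$$U_0=\{x\in U(\C_p): a(x)\notin\Lambda\}$$
is open and non-empty.

\emph{Step 3: the datum of an isotropic surface.} Let $x\in U$ be algebraic, and suppose that $Z_x$ is a surface with $\lambda_1(f|_{Z_x})>1$ on which $\sigma$ vanishes. We must show that $a(x)\in\Lambda$. Let $V\to Z_x$ be a resolution and $g$ the induced birational transformation of $V$. Let $\eta_1',\eta_2'\colon W'\to V$ be a smooth projective model of its graph which maps to $W$.

We claim that some $z\in W'$ satisfies $\eta'_1(z)=\eta'_2(z)$. The number
$$L(g)=\sum_i(-1)^i\operatorname{Tr}\big(g^*\mid H^i(V,\mc O_V)\big)$$
is the integral over the diagonal of the component in $H^2(V\times V,\mathrm{pr}_2^*\Omega^2_V)$ of the class of the graph, as in the usual proof of the holomorphic Lefschetz formula. That component is supported on the graph, so $L(g)=0$ if the graph misses the diagonal. Now use (S2). In the rational and Enriques cases $L(g)=1$. In the $K3$ case $L(g)=2$, by \S\ref{reductions}. In the abelian case $L(g)=\det(1-g^*\mid H^1(V,\mc O_V))\neq0$. This proves the claim. It also follows from (S2) that $1$ is not an eigenvalue of $g^*$ on $H^1_{\mathrm{dR}}(V)$.

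The projective birational morphism $W'\to Z_x$ is the blow-up of an ideal. The pull-back of this ideal by $\gamma_x$ is non-zero, hence invertible, because $\gamma_x(\Delta)$ is Zariski-dense in $Z_x$. So $\gamma_x$ lifts to $W'$. With $\tau(t)=t+1$ we obtain a datum $\mc D'=(V,W',\Delta,\{z\})$. Choosing a point of $F$ above the image of $z$ gives a morphism $\rho\colon\mc D'\to\mc D_X$.

\emph{Step 4: computation of $\rho^*\xi$.} Let $G$ be a primitive of $\gamma_x^*\theta$. The function $\gamma_x^*S-(\tau^*G-G)$ has zero differential, and its value at $0$ is $a(x)$. As $\sigma$ pulls back to zero on $V$,
$$\rho^*\xi=[0,dG,\gamma_x^*S]=a(x)\,e,\qquad e=[0,0,1].$$
Consider the square \eqref{square} for $\mc D'$. The group $H^1$ of its lower row is $H^0(\Delta)\oplus H^0(z)=\C_p^2$, and $e$ is the image of $(1,0)$ in $H^2(\mc D')$. In particular $e$ is $\Qnr$-rational. The group $H^1$ of the upper row is $H^0(W')=\C_p$, because $g^*-1$ is injective on $H^1_{\mathrm{dR}}(V)$. It maps to the diagonal of $\C_p^2$. Hence $e\neq0$.

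Choose a $\Qnr$-rational linear form on $H^2(\mc D')$ with value $1$ at $e$. Its composition with $\rho^*$ is $\Qnr$-rational and sends $\xi$ to $a(x)$. Therefore $a(x)\in\sum\Qnr\xi_i\subset\Lambda$.
\end{proof}

\subsection{The degree of a non-isotropic surface}

Let $X$ and $f$ be defined over a number field $K$. Call an algebraic point $x\in U$ \emph{special} if $Z_x$ is a surface, $\lambda_1(f|_{Z_x})>1$ and $\sigma|_{Z_x}\neq0$. For such a point, let $\varphi\colon V\to Z_x$ be a resolution which is an isomorphism over the smooth locus. As $p_g(V)>0$, (S2) gives a birational morphism $\varepsilon\colon V\to Y$ onto a $K3$ or abelian surface, and $f$ induces an automorphism $g$ of $Y$. The point $y=\varepsilon(\varphi^{-1}x)$ has a Zariski-dense orbit. By uniqueness of the minimal model, $(Y,g,y)$ is defined over $K(x)$. We use the notation of (S3).

\begin{lemma}\label{degree}
Let $x$ be a special point whose orbit avoids $B_1$. Then $\lambda_1(g)\leq\lambda$. If equality holds, then
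$$(H^2\cdot Z_x)\;\hat h^+(y)\,\hat h^-(y)\leq 2C_1^2\,(D^+\cdot D^-)\,(h(x)+1)^2.$$
\end{lemma}

\begin{proof}
Write $\varphi^*H=\varepsilon^*P-E$, where $P$ is nef and big and $E$ is effective and $\varepsilon$-exceptional. Write $P=m^+D^++m^-D^-+P_0$ with $P_0\cdot D^\pm=0$. By the Hodge index theorem, $m^\pm>0$ and
\begin{equation}\label{hodge}
H^2\cdot Z_x\leq P^2\leq2m^+m^-(D^+\cdot D^-).
\end{equation}
For $b\in Y$, let $h_b$ be the height on $Y\setminus\{b\}$ attached to the exceptional curve of the blow-up of $b$. For $|n|$ large, $g^ny\notin\varepsilon(E)$, and
$$\big|h(f^nx)-m^+\hat h^+(g^ny)-m^-\hat h^-(g^ny)\big|\leq|h_{P_0}(g^ny)|+C\sum_{b\in\varepsilon(E)}|h_b(g^ny)|+C.$$

Let $\epsilon$ be one of the functions $h_{P_0}$, $h_b$. We claim that
$$|\epsilon\circ g^r|\leq C'h_Y+O_r(1)\qquad(r\in\Z),$$
with $C'$ independent of $r$. For $h_{P_0}$, this holds because the classes $(g^r)^*P_0$ are bounded in $\NS(Y)_\R$: they have the same square and lie in a negative definite subspace. For $h_b$, we have $h_b\circ g^r=h_{g^{-r}b}+O_r(1)$, and the ideal of a point is generated by linear forms.

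Put $\nu=\lambda_1(g)$. By (S3), $h_Y(g^ny)=O(\nu^{|n|})$. Evaluating the claim at $g^{n-r}y$ gives
$$\limsup_{n\to+\infty}\nu^{-n}|\epsilon(g^ny)|=O(\nu^{-r})$$
for all $r>0$, so this upper limit is zero. The same applies to $g^{-1}$. Therefore
$$\lim_{n\to+\infty}\nu^{-n}h(f^{\pm n}x)=m^\pm\hat h^\pm(y)>0.$$
Both assertions now follow from Lemma \ref{upper} and \eqref{hodge}.
\end{proof}

\subsection{The field of definition}

Let $T\subset H^2(X_\C,\Q(1))$ be the orthogonal complement of $\NS(X)$. It is an irreducible Hodge structure of dimension at least $2$. Let $\Pi$ be the image of $\Gal(\Qb/K)$ acting on $T\otimes\mathbb A_{\mathrm f}$ through \'etale cohomology, where $\mathbb A_{\mathrm f}$ is the ring of finite ad\`eles. For a finite extension $L/K$, let $\Pi_L\subset\Pi$ be the image of $\Gal(\Qb/L)$. The following finiteness statement is in the spirit of \cite{OS}.

\begin{prop}\label{finite}
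Fix $\delta\geq1$. Consider the special points $x$ such that $\lambda_1(g)=\lambda$ and $[\Pi:\Pi_{K(x)}]\leq\delta$. There are finitely many pairs $(Y_j,g_j)$ over a number field such that, for each such $x$, the pair $(Y,g)$ becomes isomorphic to one of them over an extension of $K(x)$ of bounded degree.
\end{prop}

\begin{proof}
The correspondence $\varepsilon_*\varphi^*$ is non-zero on $\sigma$. By irreducibility it identifies $T$ with the rational transcendental part of $H^2(Y)(1)$. This identification respects Hodge structures and the action of $\Gal(\Qb/K(x))$. Let $M\subset T$ be the transcendental lattice of $Y$, and $M^\vee\supset M$ its dual for the intersection form of $Y$.

\emph{Step 1: Galois action.} Let $G$ be the Mumford--Tate group of $T$. For a $K3$ surface over a number field, the adelic Galois image on $H^2(1)$ contains an open subgroup of the adelic points of the Mumford--Tate group \cite{CM}. Apply this to one of the surfaces $Y$, or to its Kummer surface if it is abelian. It follows that $\Pi$ contains an open subgroup of $G(\mathbb A_{\mathrm f})$.

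The group $\Gal(\Qb/K(x))$ acts on $\NS(Y)$ through a finite subgroup of $\GL_{20}(\Z)$, whose order is bounded. Moreover $M^\vee/M\cong\NS(Y)^\vee/\NS(Y)$ equivariantly. So a subgroup of bounded index of $\Pi$ preserves $M\otimes\hat\Z$ and $M^\vee\otimes\hat\Z$, and acts trivially on their quotient. Hence there is $N\geq1$, independent of $x$, such that
\begin{equation}\label{trivial}
(\gamma^N-1)(M^\vee\otimes\hat\Z)\subset M\otimes\hat\Z\qquad\text{for all }\gamma\in\Pi.
\end{equation}

Let $\mc A\subset\End(T)$ be the span of $G(\Q)$. It is a simple algebra, since $T$ is irreducible. Fix an order $\mc R\subset\mc A$. The elements $\gamma-1$, for $\gamma\in G(\Q)$, span a non-zero two-sided ideal, so they span $\mc A$. As $G$ is connected, $N$-th powers of rational points are Zariski-dense in $G$. Thus $\mc A$ is spanned by finitely many elements $\gamma_i^N-1$ with $\gamma_i\in G(\Q)$. For a prime $l$, consider the $\Z_l$-span of
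$$\{\gamma^N-1:\gamma\in\Pi\cap G(\Q_l)\}.$$
For almost all $l$ it contains the $\gamma_i^N-1$, and hence $\mc R\otimes\Z_l$. For every $l$ it is open in $\mc A\otimes\Q_l$, since open subgroups of $G(\Q_l)$ are Zariski-dense. By \eqref{trivial} there is $n\geq1$, independent of $x$, with
\begin{equation}\label{order}
n\mc R\cdot M^\vee\subset M.
\end{equation}

\emph{Step 2: the surfaces.} By \eqref{order}, $M$ has bounded discriminant and is a module over the order $\Z+n\mc R$. By the Jordan--Zassenhaus theorem such lattices form finitely many isomorphism classes. A module isomorphism commutes with $G$, so there are finitely many integral Hodge structures $M$.

Fix one of them, together with one intersection form $b_0$ which occurs on it. The algebra $\End_{\mathrm{Hdg}}(T)$ is a number field \cite{Za}. Any other form which occurs is $b_0(u\,\cdot,\cdot)$, with $u$ in the subfield of self-adjoint elements. The element $u$ lies in a fixed fractional ideal by integrality, and has bounded norm by the bound on the discriminant. So there are finitely many $u$ up to squares of units preserving $M$, and hence finitely many lattices $M$ up to Hodge isometry. Each is the transcendental lattice of only finitely many $K3$ or abelian surfaces \cite[\S5]{BM}. Thus there are finitely many $Y$ up to isomorphism over $\C$, and so over $\Qb$.

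\emph{Step 3: the automorphisms.} In an arithmetic subgroup of a reductive group, the semisimple elements with a given characteristic polynomial form finitely many conjugacy classes \cite{BHC}. Fix $Y$ and suppose first that it is a $K3$ surface. Isometries of $\NS(Y)$ with spectral radius $\lambda$ are semisimple and have finitely many characteristic polynomials. So those preserving the positive cone form finitely many classes in $\mathrm O^+(\NS(Y))$. This group is the semidirect product of the Weyl group and the stabilizer of the ample cone, so it retracts onto the stabilizer. By the Torelli theorem, $\Aut(Y)$ maps to the stabilizer with finite kernel and with image of finite index. Hence there are finitely many $g$ up to conjugacy in $\Aut(Y)$.

If $Y$ is abelian, then by (S2) $g$ has a fixed point, and acts semisimply on $H^1(Y,\Z)$ with bounded eigenvalues. After conjugating by a translation, we apply \cite{BHC} to $\End(Y)^\times$.

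\emph{Step 4: the isomorphisms.} Let $\iota\colon(Y,g)\to(Y_j,g_j)$ be an isomorphism over $\Qb$. Over an extension of $K(x)$ of bounded degree, both pairs are defined and Galois acts trivially on both N\'eron--Severi groups. In the abelian case we also make the fixed points of $g$ and $g_j$ rational; their number is bounded. The conjugates of $\iota$ then differ from $\iota$ by automorphisms of $Y_j$ which are trivial on $\NS(Y_j)$ and, in the abelian case, fix a given point. These form a finite group depending only on $j$. So $\iota$ has boundedly many conjugates.
\end{proof}

\subsection{Key lemma and conclusion}

The following height gap is an elementary dynamical analogue of the theorem of Bombieri and Zannier on totally $\ell$-adic numbers \cite{BZ}.

\begin{lemma}[Key lemma]\label{gap}
Let $g$ be an automorphism of a smooth projective surface $Y$ over a number field $K'$, with $\lambda_1(g)=\lambda>1$. For every large prime $\ell$ and every $e\geq1$ there is $c>0$ with the following property. Let $L\supset K'$ be a number field whose completions above $\ell$ have degree at most $e$ over $\Q_\ell$. Then $\hat h^+(y)\hat h^-(y)\geq c$ for every $y\in Y(L)$ with Zariski-dense orbit.
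\end{lemma}

\begin{proof}
Embed $Y$ in a projective space. For large $\ell$, $g$ extends to an automorphism of the closure of $Y$ over $\mc O_{K'}\otimes\Z_{(\ell)}$. Let $C$ be the constant of (S3), and choose an integer $r$ with $r\log\ell\geq2C+\log2+1$. The rings $\mc O_{L_v}/\ell^r$, for $v\mid\ell$, have bounded cardinality. So there is $N\geq1$, independent of $L$ and $y$, such that $g^Ny\equiv y\pmod{\ell^r}$ at every place above $\ell$. Since $g^Ny\neq y$, the product formula, applied to a non-zero $2\times2$ minor of their homogeneous coordinates, gives
$$r\log\ell\leq h_Y(y)+h_Y(g^Ny)+\log2.$$
By (S3) we obtain $\hat h^+(y)+\hat h^-(y)\geq c_1$, where $c_1=1/(C(1+\lambda^N))$. This applies to every point $g^ny$. Choose $n\in\Z$ such that the ratio of $\lambda^n\hat h^+(y)$ to $\lambda^{-n}\hat h^-(y)$ lies in $[\lambda^{-1},\lambda]$. We get $\hat h^+(y)\hat h^-(y)\geq c_1^2/(4\lambda)$.
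\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
\emph{Choice of the open set.} The dynamical degree of an automorphism of a $K3$ or abelian surface is the spectral radius of an integer matrix of size at most $22$. Only finitely many such numbers are smaller than $\lambda$. Choose $\lambda'\in(1,\lambda)$ larger than all of them, and let $\pi$, $B_2$, $C_2$ be given by Lemma \ref{lower}. By Lemma \ref{avoid}, shrink the set $U_0$ of Proposition \ref{isotropic} so that the orbits of its points stay in $X^\circ\setminus(B_1\cup B_2)$.

Since $\pi$ is generically \'etale, $\pi(U_0)$ contains a closed polydisc with algebraic centre $(t_0,w_0)$ and radius $|p^s|$, for some $s\geq1$. Let $K$ be a number field over which $X$, $f$, $\pi$ and $(t_0,w_0)$ are defined. Apply Proposition \ref{finite} with $\delta=\deg\pi$ to obtain the pairs $(Y_j,g_j)$.

\emph{Choice of two primes.} Let $q\neq p$ be a prime which is unramified in $K$, and let $\mathfrak q\mid q$ be a place of good reduction for $X$. Inertia at $\mathfrak q$ acts trivially on $T\otimes\Q_l$ for $l\neq q$. So its image in $\Pi$ embeds in $\GL_b(\Z_q)$, where $b=\dim T$. Let $\ell$ be a prime not dividing $p\,q\,|\GL_b(\mathbb F_q)|$, and large enough for Lemma \ref{gap} to apply to every $(Y_j,g_j)$.

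\emph{A tower of fields.} We use a backward orbit of the polynomial $(z^\ell-z)/\ell$, a standard source of totally $\ell$-adic numbers (see \cite{BH}). Choose $z_n\in\Qb$ with
$$z_0=1/q,\qquad z_{n+1}^\ell-z_{n+1}=\ell z_n.$$
These numbers have the following properties.
\begin{itemize}
\item They are integral outside $q$, and in particular at $p$.
\item Their heights are bounded, because $\ell\,h(z_{n+1})\leq h(z_n)+O(1)$.
\item All their conjugates lie in $\Z_\ell$, by Hensel's lemma.
\item At every place above $q$ the valuation of $z_n$ is $-\ell^{-n}$. So the $z_n$ are distinct, and $K_n=K(z_n)$ has degree $\ell^n$ over $K$ and is totally ramified at $\mathfrak q$.
\end{itemize}
In the Galois extension of $K$ with group $\Pi$, all ramification indices at $\mathfrak q$ are prime to $\ell$. That extension is therefore linearly disjoint from $K_n$, and $\Pi_{K_n}=\Pi$.

\emph{Choice of the points.} Let $J$ be a large integer. For each $(n_1,\dots,n_d)\in\mathbb N^d$, choose $x\in U_0$ with
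$$t(x)=t_0+p^s(J+z_{n_1}),\qquad w(x)=w_0+p^s(z_{n_2},\dots,z_{n_d}).$$
These points form a Zariski-dense set $\Sigma\subset X(\Qb)$ of bounded height. If $J$ is large enough, they all satisfy \eqref{unbalanced}. With $n=\max n_i$ we have $[K_n(x):K_n]\leq\deg\pi$. Consequently $[\Pi:\Pi_{K(x)}]\leq\deg\pi$, and the local degrees of $K(x)$ above $\ell$ are bounded on $\Sigma$.

\emph{Conclusion.} Let $x\in\Sigma$, and suppose that $\dim Z_x\leq2$. By Lemma \ref{lower}, and by (S1) applied on a resolution, $Z_x$ is a surface and $\lambda_1(f|_{Z_x})\geq\lambda'$. By Proposition \ref{isotropic}, $x$ is special. By Lemma \ref{degree} and the choice of $\lambda'$, we have $\lambda_1(g)=\lambda$. By Proposition \ref{finite} we may identify $(Y,g)$ with some $(Y_j,g_j)$, and then $y$ is defined over a field with bounded local degrees above $\ell$. Lemma \ref{gap} bounds $\hat h^+(y)\hat h^-(y)$ from below. So Lemma \ref{degree} gives $H^2\cdot Z_x\leq m$, for an integer $m$ independent of $x$.

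A surface of degree at most $m$ is cut out, as a set, by hypersurfaces of degree $m$. Thus a non-zero section of $mH$ vanishes on the orbit of $x$. On the other hand, very general complex orbits are Zariski-dense \cite[Main Theorem]{LB1}. Hence, for some $r$, evaluation of $H^0(X,mH)$ at $x',f(x'),\dots,f^r(x')$ is injective for one complex point $x'$, and so for all $x'$ in a dense Zariski-open set. This open set does not contain $x$.

We have shown that the points of $\Sigma$ with $\dim Z_x\leq2$ lie in a proper closed subset of $X$. Since $\Sigma$ is Zariski-dense, it contains a point with $\dim Z_x\geq3$.
\end{proof}

\end{document}
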